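\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hm}{\operatorname{hm}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bfA}{\mathbf A}
\newcommand{\bfB}{\mathbf B}
\newcommand{\sm}{\mathsf m}

\title[Siegel Disks in H\'enon Families of Every Degree]{Siegel Disks of Bounded Type in H\'enon Families of Every Degree: Jordan Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a polynomial of one complex variable, a Siegel disk of bounded type is bounded by a Jordan curve. We prove that the same holds for complex H\'enon maps of every degree with small Jacobian, and for arbitrary two-dimensional holomorphic perturbations of polynomials that keep the rotation number.
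\end{abstract}

\maketitle

\section{Introduction}

An irrational number $\theta\in\bbT=\mathbb R/\mathbb Z$ with continued fraction $[a_0,a_1,\ldots]$ is {\it of type $N$} if $a_i\le N$ for all $i$. It is of {\it bounded type} if this holds for some $N$. Put $\mu=e^{2\pi i\theta}$. By Siegel's theorem, a polynomial with a fixed point of multiplier $\mu$ is then conjugate near that point to a rotation. The largest domain of such a conjugacy is the {\it Siegel disk}.

\begin{thm}[Douady, Ghys, Herman, \'Swi\k{a}tek, Zakeri, Shishikura, Zhang]\label{1d}
Every Siegel disk of bounded type of a polynomial of degree at least two is a quasidisk.
\end{thm}

See \cite{Do,Sw} for degree two and \cite{Za} for degree three. The general case was announced by Shishikura and is contained in \cite{Zh}. These proofs use quasiconformal surgery, which is not available in two variables.

A {\it H\'enon map} of degree $d\ge2$ is an automorphism
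$$
H(x,y)=(p(x)-by,\,x)
$$
of $\bbC^2$, where $p$ is a polynomial of degree $d$. Its Jacobian is $b$. Suppose that $0<|b|<1$ and that $H$ has a fixed point with eigenvalue $\mu$. Up to rescaling $\zeta$, there is a unique power series $\Psi$ with $\Psi'(0)\ne0$ that sends $0$ to the fixed point and satisfies
$$
H\circ\Psi(\zeta)=\Psi(\mu\zeta).
$$
Its radius of convergence is positive and finite, and we normalize it to be $1$. The bounded analytic disk $\cD=\Psi(\bbD)$ is the {\it Siegel disk} of $H$, and $\partial\cD=\overline\cD\setminus\cD$ is its boundary. The basic result on $\partial\cD$ concerns one degree and one rotation number \cite{GRY}.

\begin{thm}[Gaidashev--Radu--Yampolsky]\label{gry}
If $d=2$, $\theta=(\sqrt5-1)/2$ and $|b|$ is small enough, then $\partial\cD$ is a Jordan curve.
\end{thm}

The proof rests on a computer-assisted hyperbolicity theorem for renormalization \cite{GY}. In \cite{GRY} it is extended to eventually periodic $\theta$, conditionally on a similar hyperbolicity statement. The curve in Theorem \ref{gry} is not smooth, by Yampolsky and Yang \cite{YY}. Yang \cite{Y} showed that for a dense $G_\delta$ set of small Jacobians it is not even a quasicircle. So Theorem \ref{1d} fails for H\'enon maps as stated. We show that its topological content survives in every degree and for every rotation number of bounded type.

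\begin{mainthm}[Jordan Boundaries]
For all $d\ge2$ and $N\ge1$ there is $\bar\epsilon>0$ with the following property. Let $H$ be any H\'enon map of degree $d$ with $0<|b|<\bar\epsilon$, and let $\cD$ be the Siegel disk of a fixed point whose rotation number is of type $N$. Then $\Psi$ extends to a homeomorphism $\overline\bbD\to\overline\cD$. Thus $\partial\cD$ is a Jordan curve on which $H$ is conjugate to the rotation. Moreover, if $|\zeta|=|\zeta'|=1$ and $t=\log(1/|\zeta-\zeta'|)\ge100$, then
\begin{equation}\label{modulus}
C^{-1}e^{-3t}\le\|\Psi(\zeta)-\Psi(\zeta')\|\le C\exp\Big(-\frac{t}{2\log\log t}\Big),
\end{equation}
where $C$ depends on $H$.
\end{mainthm}

The bound $\bar\epsilon$ is uniform over all polynomials $p$ of degree $d$. We deduce the Main Theorem from a local statement that uses no algebraic structure.

\begin{thm}[Stability]\label{stab}
Let $f,g$ be holomorphic near the closure of a quasidisk $\Delta$ that is a maximal rotation domain of $f$, with rotation number $\theta$ of type $N$. Put $H_0(x,y)=(f(x),g(x))$ and $\cD_0=H_0(\Delta\times\{0\})$. Let $H_k$ be holomorphic maps converging to $H_0$ uniformly near $\overline{\cD_0}$. Suppose that $H_k$ has a fixed point tending to the center of $\cD_0$, with an eigenvalue $e^{2\pi i\theta_k}$, where $\theta_k\to\theta$ is of type $N$. Then the conclusions of the Main Theorem hold for $H_k$ when $k$ is large.
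\end{thm}

This also covers Siegel cycles, compositions of H\'enon maps with small Jacobians, and return maps that are close to a polynomial after rescaling. We prove nothing about fixed Siegel disks of H\'enon maps whose Jacobian is not small.

The main difficulty appears when several critical points are involved. In one variable, renormalization does not create critical orbits. In two variables there is no such conservation law. If two simple critical points of $p$ lie on one orbit, the composite map has local degree four. Its dependence on $y$ can then split this point into three simple critical points with distinct critical values. These can line up again at a later time, and so on. We do not decide whether the process can go on forever. We allow the number of critical points to grow without bound, and show that it grows too slowly to matter. This is why \eqref{modulus} is slightly weaker than H\"older continuity.

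The proof is an induction on the distance $\delta=e^{-T}$ to the unit circle. In Section 4 we approximate the dynamics at distance $\delta$ by a one-dimensional system. Its number of critical points is at most about exponential in the corresponding number at the scale $T'=(\log T)^{20}$. In Section 3 we prove bounds for such approximate systems, with constants given by a tower of exponentials of fixed height in the number of critical points. Each step thus loses one exponential in criticality and gains one in scale, and the induction closes. Hyperbolicity of renormalization is not used.

Several ideas come from earlier work. That long iterates of a dissipative map are almost one-dimensional is basic to \cite{BC,dCLM}. Starting from a shortest interval and transporting an estimate along its orbit is the method of Herman and \'Swi\k{a}tek \cite{Sw}. Measuring degeneration by extremal width, spreading it around the curve and comparing scales is the approach of Dudko and Lyubich \cite{DL}; see \cite{Li,DLZ} for several critical points. Those papers treat exact global maps. Our argument in Section 3 works instead with cut-off harmonic functions, so that it tolerates local and approximate data.

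\section{Preliminaries}

\subsection{Setting}

Let $\theta$ be of type $N$. Let $H$ be holomorphic and bounded on the $r_0$-neighborhood of a compact set $\cK\subset\bbC^2$, with $|\det DH|\le\beta$ there. We write $\zeta=e^{2\pi iz}$ and $z=x+iy$, and call $y>0$ the {\it height} of $z$. We assume that
$$
\Psi(z)=\sum_{k\ge0}\mathbf a_ke^{2\pi ikz}\in\cK,\qquad \|\mathbf a_1\|\ge r_0,\qquad H\circ\Psi(z)=\Psi(z+\theta).
$$
Distances $|z-z'|$ are taken modulo $1$. Put
$$
z_j=z+j\theta,\qquad M_l(z)=DH^l(\Psi(z)),\qquad s(z)=y\|\Psi'(z)\|,
$$
and $\sm=\max(|z-z'|,y,y')$ for a pair of points. Then $M_l(z)\Psi'(z)=\Psi'(z_l)$ and $s\le C$.

Constants $C,c$ may change from line to line. They depend only on $N$, $r_0$, the bounds on $\cK$ and $H$, and the constant $C_0$ below. A quantity depending on a number $D$ is {\it tame} if it is bounded by a tower of exponentials of absolutely bounded height, evaluated at $CD$. We write $C_*$ for tame quantities. Only finitely many such quantities occur.

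We use the following standard facts.

\smallskip
(a) Any $q$ consecutive points of an orbit of the rotation are $c/q$-separated and $C/q$-dense.

(b) Suppose that all products of consecutive factors in a product of $L$ matrices have norm at most $M\ge1$. Changing each factor by at most $\epsilon\le1/(2LM)$ changes these products by at most $2LM^2\epsilon$. Hence, if this bound holds for $DH$ along an orbit segment in $\cK$, then $H^L$ is defined, with derivative at most $2M$, on the ball of radius $c/(LM^2)$ about the initial point.

(c) {\it Avalanche principle} \cite[Proposition 2.2]{GS}, written in homogeneous form. Let $G_1,\ldots,G_k$ be complex $2\times2$ matrices and let $\Lambda>k$. Suppose that $\|G_i\|^2\ge\Lambda^2|\det G_i|$ and $\|G_{i+1}G_i\|>\Lambda^{-1/2}\|G_{i+1}\|\|G_i\|$ for all $i$. Then
$$
\log\|G_k\cdots G_1\|=\sum_{i=1}^{k-1}\log\|G_{i+1}G_i\|-\sum_{i=2}^{k-1}\log\|G_i\|+O(k/\Lambda).
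$$

(d) {\it Cartan's estimate} \cite[Lecture 11]{Le}. If $g:\bbD\to\bbD$ is holomorphic, $r<1$ and $t\ge1$, then $|g|\ge|g(0)|^{C(r)t}$ on $\bbD_r$, outside disks whose radii sum to at most $e^{-t}$.

\subsection{The Inductive Statements}

Always $T=\log(1/\delta)$. Put
$$
T'=(\log T)^{20},\qquad\delta'=e^{-T'},\qquad\omega(t)=\exp\big(-t/\log\log(t+100)\big).
$$
Let $D(T)=\lfloor(\log^{(k)}T)^{1/3}\rfloor$, where $\log^{(k)}$ is the $k$-fold iterated logarithm. We fix $k$ so large that, for large $T$, each of our tame quantities is at most $\log\log\log T$ when $D=D(T)$. Since $\log^{(k)}T'\le2\log\log^{(k)}T$, we have
\begin{equation}\label{Dgrowth}
\exp\big(D(T')^2\big)\le D(T)\qquad\text{for large }T.
\end{equation}
The letter $P$ denotes any quantity bounded by a fixed power of $\log\log T$. Like $C$, it may increase from line to line. In particular, tame quantities are of this form.

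The first statement describes the geometry of $\Psi$.

\smallskip
\noindent$\bfA(\delta)$: {\it for all $z,z'$ with heights in $[\delta,2]$,}
$$
s(z)\le C_0\,\omega(\log(1/y))\qquad\text{and}\qquad\|\Psi(z)-\Psi(z')\|\ge C_0^{-1}|z-z'|\,\sm^2 .
$$

The second says that there are at most $D(T)$ critical points, of degree at most $D(T)$. Put $\tau=\exp(-T^{1/10})$.

\smallskip
\noindent$\bfB(\delta)$: {\it there are an integer $1\le n\le T^3$ with $\beta^n\le e^{-T^2}$ and a set $Z\subset\bbT$ of at most $D(T)$ points such that, for $0\le l\le4n$ and $2\delta\le y\le\tau$,}
\begin{align}
\|M_l(z)\|&\le1/\tau,\tag{B1}\\
s(z_l)&\ge\tau\,s(z)\min_{|j|\le100n}\dist(x+j\theta,Z)^{\log T},\tag{B2}\\
s(z_l)&\ge\tau\,s(z)^{D(T)}.\tag{B3}
\end{align}
The distance to the empty set is taken to be $1$.

\begin{prop}[Inductive step]\label{step}
Suppose that $\beta\le c$ and $T\ge C$. If $\bfA(4\delta)$ and $\bfB(\delta')$ hold, then $\bfB(\delta)$ holds, and
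\begin{equation}\label{Q}
\begin{aligned}
s(z)&\le\omega(\log(1/y))&&\text{if }y=2\delta,\\
\|\Psi(z)-\Psi(z')\|&\ge|z-z'|\,\sm^2&&\text{if }y,y'\ge2\delta\text{ and }\sm\le e^{-\sqrt T}.
\end{aligned}
\end{equation}
\end{prop}

This is proved in Section 4.

\subsection{Rough Bounds}

We first extend $\bfA(4\delta)$ to slightly smaller heights, with a loss.

\begin{lem}\label{rough}
Assume $\bfA(4\delta)$, $\beta\le c$ and $T\ge C$. Let $z,z'$ have heights in $[\delta/4,1/100]$. Then:
\begin{enumerate}
\item[(i)] $\|M_l(z)\|\le y^{-C}$ for all $l\ge0$;
\item[(ii)] $\|\Psi(z)-\Psi(z')\|\ge\delta^C|z-z'|$;
\item[(iii)] $|z-z'|^P\le\|\Psi(z)-\Psi(z')\|\le|z-z'|^{1/P}$ if $|z-z'|\le1/T$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $v_k=\Psi'(z_k)$. In orthonormal frames whose first vectors are along $v_k$, the matrices $DH(\Psi(z_k))$ are triangular. Multiplying them gives
\begin{equation}\label{tri}
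\|M_l(z)\|\le\frac{\|v_l\|}{\|v_0\|}+\beta^l\frac{\|v_0\|}{\|v_l\|}+C\sum_{k<l}\beta^k\frac{\|v_0\|\|v_l\|}{\|v_k\|\|v_{k+1}\|}.
\end{equation}
At height $16y$ we have $\|\Psi'\|\ge cy^2$. Let $q=\lceil\log(1/y)\rceil$. For each $i\ge0$, apply (d) with $t=i+10$ to a coordinate of $\Psi'(\cdot+iq\theta)$, on the disk of radius $15.9y$ about the point of height $16y$ above $z$. We find a concentric circle, of radius between $15.2y$ and $15.8y$, on which $\|v_{iq}\|\ge y^{C(i+1)}$ for all $i$ simultaneously. Since $\|v_{k+1}\|\le C\|v_k\|$, it follows that $\|v_k\|\ge y^Ce^{-Ck}$ on this circle for all $k$. For small $\beta$, \eqref{tri} gives $\|M_l\|\le y^{-C}$ on the circle. The point $z$ lies inside it, so the maximum principle applies.

(ii) The function $u\mapsto\Psi(z+u)-\Psi(z'+u)$ on $\bbT$ has first Fourier coefficient of size at least $c|z-z'|$, and derivative at most $C\delta^{-2}|z-z'|$. So $\|\Psi(z_l)-\Psi(z_l')\|\ge c|z-z'|$ for some $l\le C\delta^{-2}$. By (i) and (b), this is impossible if (ii) fails with a large exponent.

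(iii) The logarithm of the maximum of $\|\Psi'\|$ at height $y$ is convex in $y$. Interpolating between heights $4\delta$ and $\delta/8$, we get $s(z)\le Cy^{1/A_0}$ for $y\ge\delta/4$, where $A_0=40\log\log T$. Integration gives the upper bound. If $|z-z'|\le\delta^{1/(10A_0)}$, the lower bound follows from (ii). Otherwise raise both points by $4\delta$ and use $\bfA(4\delta)$. The error is at most $CA_0\delta^{1/A_0}$, which is much smaller than $|z-z'|^3$.
\end{proof}

\section{Bounds for Planar Systems}

\subsection{Statement}

This section is one-dimensional. Fix $D,A\ge2$ and $\delta^{1/4}\le\ell<1$, and put $\rho=\ell^{2A}$. For $a\in\bbT$ consider the boxes
$$
B_a=(a-\ell,a+\ell)\times(0,\ell),\qquad B_a^+=(a-2\ell,a+2\ell)\times(-\delta/2,2\ell).
$$
A {\it chart centered at $a$} is a holomorphic function $\phi$ on $B_a^+$ such that
\begin{equation}\label{holder}
|z-z'|^A\le|\phi(z)-\phi(z')|\le|z-z'|^{1/A}.
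\end{equation}
Put $\Omega_\phi=\phi(\overline{B_a})$, and let $E_\phi$ be its complement in the sphere.

Two charts $\phi,\tilde\phi$ are {\it compatible at $x\in\bbT$} if the following holds. There is a $(1+\delta^2)$-quasiconformal homeomorphism from an open set containing the disk $\bbD(\phi(x),\rho)$ onto one containing $\bbD(\tilde\phi(x),\rho)$. It maps the part of $\Omega_\phi$ in its domain onto the part of $\Omega_{\tilde\phi}$ in its range, by $\phi(z)\mapsto\tilde\phi(z)$.

A {\it planar system} consists of at most $C/\ell$ charts with $\ell/8$-dense centers, and a set $X\subset\bbT$ of at most $D$ {\it exceptional points}, with three properties.
\begin{enumerate}
\item[(S1)] Any two charts centered within $\ell/2$ of $x$ are compatible at $x$.
\item[(S2)] If $\dist(x,X)\ge\ell/8$, there are charts $\phi,\tilde\phi$, centered within $\ell/4$ of $x$ and $x+\theta$ respectively, such that $\phi$ and $\tilde\phi(\cdot+\theta)$ are compatible at $x$.
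\item[(S3)] For $a\in X$ there are charts $\phi^-,\phi^+$ centered at $a$ and $a+\theta$ such that $\phi^+(z+\theta)=F(\phi^-(z))$. Here $F$ is a proper holomorphic map, of degree at most $D$, from a plane domain onto a disk containing the $\rho$-neighborhood of $\Omega_{\phi^+}$.
\end{enumerate}

\begin{thm}\label{planar}
There is a tame $C_*$ with the following property. Suppose that $1/\ell$ and $T$ exceed a tame function of $D$, and that $h_0:=\ell^{C_*A^3}\ge\sqrt\delta$. Let $\phi$ be a chart of a planar system, centered at $a$, and let $|x-a|\le\ell/4$. Then:
\begin{enumerate}
\item[(i)] $|\phi'(x+i\delta)|\le\delta^{1/C_*-1}$;
\item[(ii)] if $z=x+iy$ and $z'$ lie in $B_a$ and $\sm\le h_0$, then
$$
|\phi(z)-\phi(z')|\ge|z-z'|\,\sm\,\ell^{2A}\exp(-C_*\log^2T).
$$
\end{enumerate}
\end{thm}

The essential point is that $C_*$ does not depend on $A$.

\subsection{Energy}

All intervals below have length at most $h_1=\ell^{30A^2}$. A chart centered at $a$ is {\it admissible} for $J$ if $J\subset[a-\ell/2,a+\ell/2]$. We consider Lipschitz functions $u:\bbT\to[0,1]$ supported in an interval $J$. For an admissible chart $\phi$, regard $u$ as a function on $\partial\Omega_\phi$ that vanishes off $\phi(J)$. Let $U$ be its harmonic extension to $E_\phi$, and let $\cE_\phi(u)$ be the Dirichlet energy of $U$. Let $\cE(u)$ be the maximum over admissible charts. The energy of a maximum or minimum of two functions is at most the sum of their energies. We also put
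$$
u^\theta=u(\cdot+\theta),\qquad\|u\|^2=\iint\frac{|u(x)-u(x')|^2}{|x-x'|^2}\,dx\,dx' .
$$
A {\it bump over $I$} is a function equal to $1$ on $I$ and supported in the concentric interval $3I$. Let $t_I$ be the piecewise linear one.

Map $E_\phi$ conformally onto a half-plane, sending the midpoint of the top side of the box to $\infty$. This {\it exterior coordinate} assigns a length $\lambda(I)$ to intervals. If $I^\pm$ are the neighbors of $I$ in $3I$, put
$$
w_\phi(I)=\log\Big(1+\frac{\lambda(I)}{\lambda(I^-)}\Big)+\log\Big(1+\frac{\lambda(I)}{\lambda(I^+)}\Big).
$$
Let $W(h)$ be the supremum of $w_\phi(I)$ over $|I|=h$ and admissible $\phi$.

By the Douglas formula, $2\pi\cE_\phi(u)$ is the integral of $|u(x)-u(x')|^2$ against the measure $d\lambda\,d\lambda'/(\lambda-\lambda')^2$. This measure gives mass $w_\phi(I)$ to the product of $I$ and the complement of $3I$. Splitting the integral dyadically according to $|x-x'|$, we get
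\begin{equation}\label{douglas}
w_\phi(I)\le\pi\cE_\phi(u)\ \text{ for every bump $u$ over $I$},\qquad\cE(t_I)\le C\sum_{k\ge0}2^{-k}W(2^{-k}|I|).
\end{equation}

By \eqref{holder}, the function $\max(0,1-|I|^{-A}\dist(\cdot,\phi(I)))$ extends a bump over $I$. Hence $W(h)\le Ch^{-2A}$. Next, $\phi$ is univalent to depth $\delta/2$ below the box. By Schwarz reflection and Koebe's theorem, the exterior coordinate has bounded distortion on intervals of length $\delta/10$. Hence $W(h)\le C$ for $h\le\delta/100$.

If $\xi$ is a Lipschitz function equal to $1$ near the support of the boundary values of $U$, integration by parts gives
\begin{equation}\label{cut}
\int|\nabla(\xi U)|^2=\int|\nabla U|^2+\int U^2|\nabla\xi|^2 .
\end{equation}
Write $\hm(w,J)$ for the harmonic measure of $\phi(J)$ in $E_\phi$ seen from $w$, so that $U\le\hm(\cdot,J)$. Take for $\xi$ a cutoff $\xi_0$ supported in $\bbD(\phi(x),\rho)$, $x\in J$, and equal to $1$ on the disk of half the radius. By Beurling's estimate, $U\le C(|J|^{1/A}/\rho)^{1/2}$ where $\nabla\xi_0\ne0$. So this cutoff costs at most
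$$
C\rho^{-3}|J|^{1/(2A)}\int\hm(w,J)\,d\mathrm{Area}(w),
$$
where the integral is over a fixed disk of radius $2$. The function $\xi_0U$ can be transported to any compatible chart. Thus a change of chart, or a passage from $u$ to $u^\theta$ by (S2), increases the energy by at most this cost and a factor $1+\delta^2$.

We shall follow intervals $J-j\theta$, with $|J|\ge\delta^{3/2}$, for at most $1/(\ell|J|)$ steps. They cover each point at most $C/\ell$ times, and there are at most $C/\ell$ charts. So the costs add up to at most $C\ell^{-2}\rho^{-3}h_1^{1/(2A)}\le1$, and the factors multiply to at most $2$. {\it These losses affect only the constants, and we omit them from now on.}

\subsection{Passing a Critical Value}

Fix an exceptional point, and work in the chart $\phi^+$. For an interval $J$ put $Q(J)=J\times[0,|J|]$ and
$$
R(J)=\phi^+(Q(J))\cup\{w\in E_{\phi^+}:\hm(w,J)\ge1/2\}.
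$$
This is a closed Jordan domain that increases with $J$. By Beurling's estimate, its diameter is much smaller than $\rho$. In a family of disjoint intervals, a given point lies in $R(J)$ for at most two.

Suppose that $\partial R(J_0)$ contains no critical value of $F$. We call $J_0$ {\it cutting} if the component of $F^{-1}(R(J_0))$ that contains $\phi^-(J_0-\theta)$ is mapped with degree at least two.

\begin{lem}\label{pass}
Let $u$ be supported in $J$.
\begin{enumerate}
\item[(a)] Always $\cE(u^\theta)\le D\,\cE(u)+C_*(1+\|u\|^2)$.
\item[(b)] Suppose that $R(J)$ contains no critical value, or that all those it contains are interior to $R(J_0)$ for a non-cutting $J_0\subset\operatorname{int}J$. Then
$$
\cE(u^\theta)\le\cE(u)+C_*\sum\hm(v,J),
$$
where the sum is over the critical values $v\in E_{\phi^+}\setminus R(J)$.
\item[(c)] Suppose that all critical values in $R(J)$ are interior to $R(J_0)$ for a cutting $J_0\subset\operatorname{int}J$. Suppose that $u=0$ on $J_0$ and that $u$ is $L$-Lipschitz, with $L|J|\ge1$. Let $u_1$ be the part of $u$ on either side of $J_0$. Then
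$$
\cE(u_1^\theta)\le\cE(u)+C_*L|J|.
$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) Extend $u$ to the box with support in $Q(3J)$ and energy at most $C(1+\|u\|^2)$. Together with $\xi_0U$ this defines a compactly supported function on the range of $F$. Compose it with $F$.

For (b) and (c), we first make $U$ vanish on slits. Suppose that its boundary values are supported in an arc of harmonic measure $\varpi\le1/2$, seen from a point $v$. Map $E_{\phi^+}$ to $\bbD$, sending $v$ to $0$ and the midpoint of the arc to $1$. Call the preimage of $[-1,0]$ the slit of $v$. On the $1/4$-neighborhood of $[-1,0]$ we have $U\le C\varpi$. By \eqref{cut}, a cutoff makes $U$ vanish on the slit at cost $C\varpi$.

Do this for each critical value in $E_{\phi^+}\setminus R(J)$, using the arc $\phi^+(J)$. These slits avoid $R(J_0)$ and end outside $\phi^+(J)$. In case (c), do it also for each critical value in $E_{\phi^+}\cap R(J_0)$, using the complement of $\phi^+(J_0)$. These slits lie in the interior of $R(J_0)$ and end in $\phi^+(J_0)$.

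Multiply $U$ by all these cutoffs and by $\xi_0$. Extend the result to $\Omega_{\phi^+}$ by $\max(0,u(x)-Ly)$, where $L\ge1/|J|$ is a Lipschitz constant of $u$. This extension is supported in $Q(J)$ and has energy at most $CL|J|$. We obtain a function $V$ on $\bbC$.

Now we build a closed connected unbounded set $\Gamma$ on which $V=0$. It contains the slits. Join the endpoints of the slits of the first kind, and the critical values in $\Omega_{\phi^+}\setminus R(J)$, to the top side of the box by paths in the closed box that avoid $Q(J)$. In case (c), join the other endpoints, and the critical values in $\phi^+(Q(J_0))$, to the top by vertical segments. Finally, add the top side and a ray from it to $\infty$ that avoids the support of $\xi_0$.

The complement of $\Gamma$ in the range of $F$ has simply connected components. In case (b), let $O$ be the one containing $\phi^+(Q(J))$. Its critical values, if any, are in $R(J_0)\subset O$, and $J_0$ is non-cutting. So the branch of $F^{-1}$ that sends $\phi^+(z+\theta)$ to $\phi^-(z)$ extends to a branch $g$ on $O$. Put $\tilde V=V\circ F$ on $g(O)$ and $\tilde V=0$ elsewhere. This is a continuous function with values $u^\theta$ on $\partial\Omega_{\phi^-}$. The interior extension lifts into $\Omega_{\phi^-}$, so it contributes nothing to the energy on $E_{\phi^-}$. This proves (b).

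In case (c), let $S_1,S_2$ be the images of the two parts of $Q(J)$ on either side of $J_0$, with $S_1$ on the side of $u_1$. They are joined by the exterior arc of $\partial R(J_0)$, and all three avoid $\Gamma$. So they lie in one component $O$, which contains no critical value. Let $g$ be the branch of $F^{-1}$ on $O$ that sends $S_1$ into $\Omega_{\phi^-}$. Since $J_0$ is cutting, the loop $\partial R(J_0)$ does not lift to a closed loop. As $F$ is injective on $\Omega_{\phi^-}$, this means that $g(S_2)$ is disjoint from $\Omega_{\phi^-}$. Define $\tilde V$ as before. Its boundary values are now $u_1^\theta$, and its energy on $E_{\phi^-}$ is at most the total energy of $V$.
\end{proof}

\subsection{A Logarithmic Bound}

\begin{lem}[Spreading]\label{spread}
Let $u$ be supported in an interval of length $h\ge\delta^{3/2}$, and equal to $1$ on an interval of length $ch/D^2$. Then every interval $I$ of length $h$ has a bump $u_I$, which is a maximum of translates of $u$, with
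$$
\cE(u_I)\le C_*\big(\cE(u)+1+\|u\|^2\big).
$$
The term $\|u\|^2$ can be dropped if Lemma \ref{pass}(b) applies at each exceptional step.
\end{lem}

\begin{proof}
Consider $u(\cdot+j\theta)$ for $0\le j\le CD^2/h$. The supports cover each point at most $CD^2$ times. Hence $R(J)$ contains a critical value at no more than $CD^4$ steps, and at these we use Lemma \ref{pass}(a). At the other exceptional steps we use (b). The harmonic measures in (b) sum to at most $CD^2$ for each critical value. So each translate satisfies the stated bound. We can cover $I$ by $CD^2$ of the intervals on which the translates equal $1$, all of them meeting $I$. Take the maximum of these translates.
\end{proof}

\begin{lem}\label{seed}
Let $M\ge2$ be an integer and $Mh\le h_1$. There is a bump $u$ over some interval of length $h/3$ such that
$$
\cE(u)\le C\big(1+W(Mh/3)/M\big)\qquad\text{and}\qquad\|u\|^2\le C(T+\cE(u)).
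$$
\end{lem}

\begin{proof}
Take $10M$ consecutive intervals $I_i$ of length $h/3$ in one chart, with exterior lengths $\lambda_i$. If $\lambda_i\le\lambda_{i\pm1}$ for some $i$, then $w_\phi(I_i)\le2\log2$. Otherwise the sequence has a monotone run of length $3M$, say $\lambda_1\ge\cdots\ge\lambda_{3M}$. Looking at the union of its middle third, we get
$$
\log\frac{\lambda_{M+1}}{M\lambda_{2M+1}}\le W(Mh/3).
$$
So $w_\phi(I_i)\le C+W(Mh/3)/M$ for some $i$ in that third.

Let $u$ be the bump over $I_i$ that is piecewise linear in the exterior coordinate, with ramps of lengths $\min(\lambda_i,\lambda_{i\pm1})$. The Douglas formula gives $\cE_\phi(u)\le C(1+w_\phi(I_i))$. Since $u$ is monotone on each side, $\int|u(x+t)-u(x)|^2dx\le2\min(t,h)$. So pairs at distance at least $\delta/100$ contribute at most $CT$ to $\|u\|^2$. Closer pairs contribute at most $C\cE_\phi(u)$, by bounded distortion of the exterior coordinate.
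\end{proof}

\begin{prop}\label{weak}
For a suitable tame $C_*$, we have $W(h)\le C_*T$ whenever $h\le h_0=\ell^{C_*A^3}$.
\end{prop}

\begin{proof}
Let $K(h)=\sup_{h'\le h}W(h')$. The last two lemmas and \eqref{douglas} give, for a tame $M$,
$$
K(h/M)\le\tfrac12K(h)+C_*T\qquad(h\le h_1).
$$
Apply this first with $h=h_1$. Since $W\le Ch^{-2A}$, we get $K(h_1)\le\ell^{-70A^3}+C_*T$. Then apply it $\lceil70A^3\log_2(1/\ell)\rceil$ times.
\end{proof}

\subsection{Uniform Bounds at Most Scales}

For each exceptional point and each critical value $v$ of its map $F$, choose a shortest interval $J_v$, admissible for $\phi^+$, with $v\in R(J_v)$, if there is one. The {\it special scales} are the lengths $|J_v|$ and the distances between the midpoints of two intervals $J_v,J_{v'}$ that belong to the same $F$. There are at most $D^3$ of them.

\begin{prop}\label{contract}
There is a tame $M_*$ with the following property. Suppose that $[h_-,h_+]\subset(0,h_0]$ contains no special scale, and let $K$ be the supremum of $W$ on it. Then
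$$
W(h)\le\tfrac12K+M_*\qquad\text{for}\quad M_*Th_-\le h\le h_+/M_* .
$$
\end{prop}

\begin{proof}
We may assume that $h\ge\delta/100$. All lengths used below are within a tame factor of $h$, and $M_*$ is chosen last. For intervals of such lengths, \eqref{douglas} and Proposition \ref{weak} give
\begin{equation}\label{trap}
\cE(t_I)\le C(K+1).
\end{equation}

For each $F$, the intervals $J_v$ shorter than $h_-$ fall into groups whose midpoints are within $h_-$ of each other. Different groups are more than $h_+$ apart. Enclose each group in the middle of an interval $J_0$ of length $20h_-$, which we call a {\it hole}. We keep only the holes centered within $\ell/4$ of the center of $\phi^+$, since the others are never met. There are at most $D^2$ holes; let $x_i$ be their midpoints.

If a support $J$ meets no hole, then $R(J)$ contains no critical value. If it meets a hole $J_0$, then the critical values in $R(3J)$ are interior to $R(J_0)$.

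Suppose that no hole is cutting. Then Lemma \ref{pass}(b) applies at each exceptional step, with $J$ or $3J$. Lemmas \ref{spread} and \ref{seed} give $W(h)\le C_*(K/M+1)$ for any tame $M$, and we are done. So assume that some hole is cutting.

\smallskip
{\it Step 1: from wide bumps to narrow ones.} Let $\kappa=c/D^2$, with $c$ small. Let $\chi$ be supported in an interval $J$ of length $r$, and equal to $1$ on an interval of length $h$. For each hole, let $\chi_i$ vanish on that hole and equal $1$ for $\kappa h\le|x-x_i|\le3r$. Suppose that all these functions are $\Lambda/h$-Lipschitz and are supported in intervals of length at most $\Lambda h$. We claim that every interval $I$ of length $h$ has a $\Lambda/h$-Lipschitz bump $u_I$ with
\begin{equation}\label{narrow}
\cE(u_I)\le C_*\Big(\cE(\chi)+\frac rh\sum_i\cE(\chi_i)+\Lambda^3\Big).
\end{equation}

Fix a cutting hole, with midpoint $x_1$. Choose $q\le C/h$ so that the points $x_1+j\theta$, $0\le j<q$, are $h/4$-dense. The interval where $\chi=1$ contains at most $CD^2$ of the points $x_i+j\theta$ with $0\le j<q$. So its middle third contains an interval $G$ of length $\kappa h$ at distance at least $\kappa h$ from all these points.

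Starting with $\chi$, apply $u\mapsto u^\theta$ a total of $q$ times, with the following modification. Whenever $J-j\theta$ meets the first hole, use the exceptional map to which that hole belongs. At any step where $J-j\theta$ meets a cutting hole of the map in use, first replace $u$ by $\min(u,\chi_i)$. Then keep only the part on the side of $G-j\theta$, and use Lemma \ref{pass}(c). There are at most $CD^2r/h$ such steps, and each costs at most $\cE(\chi_i)+C_*\Lambda^2$. At the other exceptional steps, Lemma \ref{pass}(b) applies, with total cost at most $C_*r/h$.

The final function equals $1$ on $G-q\theta$. It has been cut off at the nearest points of the orbit of $x_1$ on both sides of $G$, so it is supported in an interval of length $h$. Lemma \ref{spread} now gives \eqref{narrow}.

\smallskip
{\it Step 2: finding wide bumps of small energy.} Let $m\ge1$, $q\ge10$ and $r>0$. Let $f_k$, $0\le k<2^m$, be the piecewise linear bump over $[-rq^{-k},rq^{-k}]$. Consider the Hilbert norm whose square is $\sum_i\cE_{\phi_i^+}(f(\cdot-x_i))$, where $\phi_i^+$ is the chart of the $i$th hole. By \eqref{trap}, each $f_k$ has squared norm at most $CD^2(K+1)$.

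Average the $f_k$ over dyadic blocks of indices. By the parallelogram law, passing from one generation of blocks to the next lowers the mean squared norm by a quarter of the mean squared distance between sibling blocks. There are $m$ generations. So two sibling blocks have averages whose difference $f$ satisfies
$$
\sum_i\cE(f(\cdot-x_i))\le CD^2\Big(\frac{K+1}m+1\Big).
$$
The function $f$ takes values in $[0,1]$. It equals $1$ for $3r'/q\le|x|\le r'$, for some $r'\ge rq^{-2^m}$. It vanishes for $|x|\le rq^{-2^m}$ and for $|x|\ge3r$, and it is $q^{2^m}/r$-Lipschitz.

\smallskip
{\it Step 3: some scale is good.} Let $\epsilon>0$. We claim that there is $M_\epsilon$, bounded by a tower of fixed height in $CD/\epsilon$, with the following property. Every range $[r/M_\epsilon,r]$ contains a length $h$ such that all intervals of length $h$ have $M_\epsilon/h$-Lipschitz bumps of energy at most $\epsilon K+M_\epsilon$.

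Let $m_1=\lceil C_*/\epsilon\rceil$ and $M_1=10^{2^{m_1}+2}$. Use Step 2 with $m=m_1M_1$ and $q=100M_1/\kappa$ to obtain the functions $\chi_i$ and a radius $r'$. Use it again with $m=m_1$, $q=10$ and radius $r'/20$ to obtain $\chi$. The ratio of the length of the support of $\chi$ to the length of an interval where $\chi=1$ is at most $M_1$. The hypotheses of Step 1 hold, and \eqref{narrow} proves the claim.

\smallskip
{\it Step 4: the given scale is good.} Take $\epsilon=1/C_*$ with $C_*$ large, and $\epsilon'=\epsilon/(10D^2M_\epsilon)$. By Step 3, there is a bump $\chi$ of energy at most $\epsilon K+M_\epsilon$ over an interval of length between $h$ and $M_\epsilon h$. Its support has length $r\le3M_\epsilon h$.

By Step 3 with $\epsilon'$, there are bumps $u_i',u_i''$ of energy at most $\epsilon'K+M_{\epsilon'}$ over intervals centered at $x_i$. We choose the first of length at least $6r$ and the second of length at most $\kappa h/3$, both within a tame factor of $h$. Apply Step 1 with $\chi_i=\min(u_i',1-u_i'')$. By \eqref{narrow} and \eqref{douglas}, we get $W(h)\le K/2+C_*$.
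\end{proof}

\subsection{Proof of Theorem \ref{planar}}

Start from Proposition \ref{weak} and apply Proposition \ref{contract} about $\log_2(C_*T)$ times. Then use \eqref{douglas} as in \eqref{trap}. We obtain
\begin{equation}\label{good}
\cE(t_I)\le C_*\qquad\text{for all $I$ with }|I|=h,
\end{equation}
unless $h$ is within a factor $\exp(C_*\log^2T)$ of $h_0$ or of a special scale. So \eqref{good} holds for all but $C_*\log^2T$ of the dyadic lengths $h\le h_0$.

For such an interval $I$, let $Y=\phi(Q(I))$, and let $Y'$ be the image of $\overline{B_a}\setminus(3I\times[0,2h))$. The bump $t_I$ extends to a function on the sphere, of energy at most $C_*$, that equals $1$ on $Y$ and $0$ on $Y'$. Both sets are connected, and $\diam Y\le\diam Y'$ by \eqref{holder}. Integrating over circles that meet both sets, we get
\begin{equation}\label{sep}
\dist(Y,Y')\ge\diam Y/C_* .
\end{equation}

(i) Take intervals $I_1\subset I_2\subset\cdots$ centered at $x$ that satisfy \eqref{good}, with $|I_{k+1}|\ge4|I_k|$. By \eqref{sep}, the images of the top midpoints of $Q(I_k),\ldots,Q(I_{k+m})$ are at mutual distances at least $\diam\phi(Q(I_k))/C_*$. They all lie in $\phi(Q(I_{k+m}))$. Comparing areas, we see that the diameter at least doubles when $k$ increases by a tame number $m$. There are at least $T/10$ such intervals with lengths between $4\delta$ and $h_0$. So the image of the smallest square has diameter at most $\delta^{1/C_*}$, and (i) follows from Cauchy's estimate.

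(ii) By \eqref{holder} at the top of the box and Koebe's distortion theorem, $|\phi'|\ge c\,y\,\ell^A$ at height $y$ near $x$. Choose $h\le|z-z'|/10$ satisfying \eqref{good}, with $h\ge|z-z'|\exp(-C_*\log^2T)$. If one of the two heights exceeds $h$, apply Koebe's $1/4$-theorem at the higher point. Otherwise apply \eqref{sep} to the interval of length $h$ centered at $x$, for which $\diam Y\ge ch^2\ell^A$. \qed

\section{One-Dimensional Approximation}

In this section we assume the hypotheses of Proposition \ref{step}. Put
$$
e_k=\exp\big(-(T')^{k/10}\big).
$$
Then $e_{k+1}\ll e_k^P$, $e_1\ll T^{-C}$ and $e_{20}\gg\exp(-T^{1/10})$. Let $m$ and $Z$ be the integer and the set provided by $\bfB(\delta')$, and let $D'=D(T')$. In that statement we have $\tau=e_1$, $\delta'=e_{10}$, $\beta^m\le e_{20}$ and $\log T'\le P$. We shall use boxes of size
$$
\ell=e_5 .
$$

\subsection{Long Orbits}

For each pair $a,a'\in Z$ there is at most one $j$ with $|j|\le T^4$ and $|a+j\theta-a'|\le10^3e_2$. By the pigeonhole principle we can choose $k\le2(D')^2$ such that $n=10^{6k}\lceil T^2\rceil$ and $\eta=10^{-6k}e_2$ have the following property:
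\begin{equation}\label{gap}
|j|\le10^4n,\ \ |a+j\theta-a'|\le10^3\eta\quad\Longrightarrow\quad|j|\le n/10,\ \ |a+j\theta-a'|\le\eta/10 .
\end{equation}
So the existence of such a $j$ is an equivalence relation on $Z$. Let $Z_0$ be a set of representatives. Let $X$ consist of the points $a'-j\theta$, where $a'\in Z$ is related as in \eqref{gap} to its representative $a\in Z_0$. Then $\#X\le D'$.

A time $j$ is a {\it visit} of $x$ if $\dist(x+j\theta,Z)<\eta$. Any $T^5$ consecutive times contain at most $D'$ visits. An interval of times is {\it quiet} if it contains no time within $200m$ of a visit.

\begin{lem}\label{long}
Let $0\le l\le T^4$.
\begin{enumerate}
\item[(i)] $\|M_l(z)\|\le1/e_4$ whenever $y\ge\delta/4$.
\end{enumerate}
Suppose in addition that $e_6\le y\le e_3$. Then:
\begin{enumerate}
\item[(ii)] if $[0,l]$ is quiet, then $s(z_l)\ge e_4^3\,s(z)$;
\item[(iii)] if $\dist(x+j\theta,Z)\ge\ell/10$ for $-n\le j\le l+n$, then $s(z_l)\ge\ell^Ps(z)$;
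\item[(iv)] always $s(z_l)\ge e_4^P\,s(z)^E$, where $E=(D')^{101D'}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $y\ge e_3$, (i) follows from Lemma \ref{rough}(i) and the maximum principle. Let $y\le e_3$, and let $z^0=x+ie_3$. By Lemma \ref{rough}(iii), the orbits of $\Psi(z)$ and $\Psi(z^0)$ stay $e_3^{1/P}$-close. By (B1) and fact (b), the products of $DH$ over at most $4m$ steps along the two orbits differ by at most $e_3^{1/P}$. In particular, they have norm at most $2/e_1$.

Consider a quiet interval, extended by $m$ to the left if we wish. By (B2), the products over at most $4m$ steps in it have norm at least $e_2^P$ along the orbit of $z^0$. Divide it into blocks of lengths between $m$ and $2m$. Apply the avalanche principle, with $\Lambda=1/e_{10}$, to both orbits. The two full products then have norms within a factor $2$ of each other. Along the orbit of $z^0$ the norm is between $e_3^3$ and $e_3^{-C}$, by $\bfA(4\delta)$ and Lemma \ref{rough}(i).

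Any interval of length $l$ splits into at most $D'+1$ quiet intervals and at most $101D'$ intervals of length at most $4m$. Multiplying the upper bounds proves (i).

For (ii), we have shown that $\|M_{m+l}(z_{-m})\|\ge e_4$. The matrix $M_m(z_{-m})$ maps any unit vector to a vector of length at most $1/e_4$, whose component orthogonal to $\Psi'(z)$ is at most $\beta^me_6^{-4}\le e_{19}$. Hence
$$
e_4\le e_4^{-1}s(z_l)/s(z)+e_4^{-1}e_{19},
$$
and (ii) follows. For (iii) and (iv), use the same splitting. Apply (ii) to the quiet intervals, and (B2) or (B3) to the others.
\end{proof}

\subsection{Charts}

Say that a time $j$ is {\it good} for $a\in\bbT$ if $[j-n,j]$ is quiet for $a$. Let $S_a$ be the box $|x-a|\le10\ell$, $\delta/2\le y\le10\ell$.

\begin{lem}\label{chart}
Let $j$ be good for $a$. There is a linear functional $\Pi$ of norm one such that $\phi(z)=\Pi(\Psi(z_j))$ satisfies
\begin{equation}\label{bilip}
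|\phi(z)-\phi(z')|\ge e_4^C\,\|\Psi(z_j)-\Psi(z_j')\|\qquad(z,z'\in S_a).
\end{equation}
Let $\tilde\phi$ be obtained in the same way from a time $\tilde j\in[j,j+100n]$ that is good for a point within $2\ell$ of $a$. Then there is a holomorphic function $F$, bounded by $C$ on the disk of radius $e_4^C$ about $\phi(a+i\delta)$, such that $\tilde\phi-F\circ\phi$ and its derivative are at most $e^{-T^2/3}$ on $S_a$.
\end{lem}

\begin{proof}
Let $q=\Psi(a+ie_6+(j-n)\theta)$. By Lemma \ref{long} and fact (b), $H^n$ is defined and bounded on the ball of radius $e_4^3$ about $q$, and $\|DH^n(q)\|\ge e_4^3$. Choose unitary coordinates in the source and target such that $H^n=(X_1,X_2)$ and $|\partial_1X_1(q)|\ge e_4^3$. Then $X_1$ and the second source coordinate form a coordinate system on a bidisk of radius $e_4^C$. In this system, the derivative of $X_2$ in the second variable is $\det DH^n/\partial_1X_1$. So the image of the bidisk lies within $\beta^ne_4^{-4}$ of the graph of a bounded holomorphic function $\gamma$ of $X_1$.

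Let $\Pi$ be the first target coordinate. By Lemma \ref{rough}(iii), the bidisk contains $\Psi(z_{j-n})$ for all $z$ within $\delta/4$ of $S_a$. Since $\beta^n\le e^{-T^2}$, it follows that $\Psi(z_j)-(\phi(z),\gamma(\phi(z)))$ and its derivative are at most $e^{-T^2/2}$ on $S_a$. This error is negligible compared with Lemma \ref{rough}(ii), which proves \eqref{bilip}. Finally, put $F(w)=\tilde\Pi\circ H^{\tilde j-j}(w,\gamma(w))$, and use Lemma \ref{long}(i) and fact (b) again.
\end{proof}

By Lemmas \ref{chart} and \ref{rough}(iii), $\phi$ satisfies \eqref{holder} with $A\le P$. Also $|F'(\phi(z))|$ is within a factor $e_4^{-C}$ of $s(z_{\tilde j})/s(z_j)$, and $|F''|\le e_4^{-C}$ on a slightly smaller disk. Lemma \ref{long}(iii), applied at height $e_6$, therefore gives
\begin{equation}\label{noncrit}
|F'(\phi(z))|\ge\ell^P
\end{equation}
at that height, provided that $\dist(x+i\theta,Z)\ge\ell/10$ for all times $j-n\le i\le\tilde j+n$. The same bound holds at all smaller heights above $x$, since there $\phi$ changes by at most $e_6^{1/P}$.

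\subsection{The Planar System}

As centers, take an $\ell/8$-dense set with at most $C/\ell$ points that contains $X$ and $X+\theta$. For a center $a$, put $j_a=3n$ if $\dist(a+j\theta,Z_0)\le3\eta$ for some $j\in[-10n,-1]$, and $j_a=-3n$ otherwise.

By \eqref{gap}, each visit occurs within $n/10$ of a time at which the orbit is $2\eta$-close to $Z_0$. Two times at which it is $4\eta$-close to $Z_0$ are more than $10^4n$ apart. Hence $j_a$ is good for $a$. Let $\phi_a$ be given by Lemma \ref{chart}. The charts of our system are the functions $\phi_a(\cdot+i\delta)$.

Let $a$ and $a'$ be centers within $\ell/2$ of $x$ and $x+e\theta$ respectively, where $e\in\{0,1\}$. Consider the interval of times between $j_a$ and $j_{a'}+e$. By the definition of $j_a$, this interval, enlarged by $n$ on both sides, is quiet for $x$, with one exception. The exception is when $e=1$, $j_a=-3n$, $j_{a'}=3n$ and $x$ is $4\eta$-close to $Z_0$. In that case, by \eqref{gap}, the condition for \eqref{noncrit} still holds if $\dist(x,X)\ge\ell/10$.

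So \eqref{noncrit} holds for all the pairs of charts needed in (S1) and (S2). Let $\phi$ be the earlier chart of such a pair and $\tilde\phi$ the later one. Then $F$ is univalent on a disk of radius $\ell^P$ about the point in question. Cut off the error $F\circ\phi-\tilde\phi$ outside the box of $\tilde\phi$, at scale $\delta$. Since $|\tilde\phi'|\ge\delta^C$, this gives a diffeomorphism $\Phi$ of $\bbC$, $\delta^3$-close to the identity in $C^1$, with $\Phi\circ\tilde\phi=F\circ\phi$ on the closed box. By \eqref{holder}, on a smaller disk of radius $\ell^P$ the map $\Phi^{-1}\circ F$ matches the two boxes exactly. This proves (S1) and (S2), with $A\le P$.

It remains to check (S3). This is where we count critical points. Let $a\in X$, so that $j_a=-3n$ and $j_{a+\theta}=3n$. Put $\phi=\phi_a$, and let $F$ be the map from $\phi$ to $\phi_{a+\theta}(\cdot+\theta)$. We replace the latter function by $F\circ\phi$. The change is so small that \eqref{bilip} and all the compatibilities persist.

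Choose $z^*\in S_a$ maximizing $y|\phi'(z)|$ among the points of height at least $e_6$. Let $\sigma$ be the maximum, and put $w_0=\phi(z^*)$. Then $\ell^4\le\sigma\le\ell^{1/P}$. Any two points of this part of $S_a$ are joined in it by a path of hyperbolic length at most $CT'$. The remaining part adds at most $e_6^{1/P}$ to the diameter of the image. So
$$
\phi(S_a)\subset\bbD(w_0,\sigma^{9/10}).
$$
By Lemma \ref{long}(iv), $|F'(w_0)|\ge\sigma^E$. On the other hand, $|F'|\le e_4^{-C}$ on a disk of radius $e_4^C$ about $w_0$, and $e_4^P\gg\sigma^{1/100}$. By Jensen's formula, $F'$ has at most $3E$ zeros $c_i$ in $\bbD(w_0,\sigma^{1/2})$. Write
\begin{equation}\label{factor}
F'(w)=g(w)\prod_i(w-c_i).
\end{equation}
Then $|g(w_0)|\ge\sigma^E$, and $|g|\le1/\sigma$ by the maximum principle. Since $g$ has no zeros in $\bbD(w_0,\sigma^{1/2})$, the Borel--Carath\'eodory inequality gives $g/g(w_0)=1+O(\sigma^{1/20})$ on $\bbD(w_0,\sigma^{3/5})$.

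Put $\kappa=1/(100E)$. Choose $r\in[\sigma^{4/5},\sigma^{7/10}]$ such that no $|c_i-w_0|$ lies in $[r\sigma^\kappa,r\sigma^{-\kappa}]$. Let $k-1$ be the number of $c_i$ in $\bbD(w_0,r)$. Integrating \eqref{factor}, we get on this disk
$$
F(w)-F(w_0)=\alpha(w-w_0)^k+O\big(\sigma^{\kappa/2}|\alpha|r^k\big),\qquad\alpha\ne0 .
$$
By Rouch\'e's theorem, $F$ is a proper map of degree at most $k$ from a domain containing $\phi(S_a)$ onto $\bbD(F(w_0),|\alpha|r^k/2)$. The image of $\phi(S_a)$ lies in the concentric disk of one tenth the radius. By \eqref{Dgrowth},
\begin{equation}\label{count}
(3E+1)D'\le D(T).
\end{equation}
So we have a planar system with $D=D(T)$ and $A\le P$.

\subsection{Proof of Proposition \ref{step}}

Theorem \ref{planar} applies, with $h_0\ge e_6$ and $C_*\le\log\log\log T$.

To bound $s(z)$ at height $2\delta$, use a chart at the point $z-4n\theta$. Its time precedes that of $z$. So Lemma \ref{long}(i), \eqref{bilip} and Theorem \ref{planar}(i) give
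$$
s(z)\le e_4^{-C}\delta^{1/C_*}\le\omega(\log(1/y)).
$$
For the lower bound in \eqref{Q}, use a chart at $z+4n\theta$, whose time is later. Fact (b) and Theorem \ref{planar}(ii) give
$$
\|\Psi(z)-\Psi(z')\|\ge e_6\exp(-C_*\log^2T)\,|z-z'|\,\sm\ge|z-z'|\,\sm^2 .
$$

We verify $\bfB(\delta)$ with the integer $n$ chosen above. Here $\tau=\exp(-T^{1/10})\ll\ell^P$, and (B1) follows from Lemma \ref{long}(i). For each $a\in X$ and each zero $c_i$ in \eqref{factor}, choose a point of $S_a$ that minimizes $|\phi(z)-c_i|$. Let $\tilde Z$ be the set of real parts of these points. By \eqref{count}, $\#\tilde Z\le D(T)$. For $z\in S_a$, the triangle inequality and \eqref{holder} give
\begin{equation}\label{d1}
|\phi(z)-c_i|\ge\tfrac12\dist(x,\tilde Z)^P .
\end{equation}
Since $F\circ\phi$ is univalent, $c_i$ is not in the image of the interior of $S_a$. So, for $|x-a|\le\ell$ and $2\delta\le y\le\tau$, Koebe's theorem gives
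\begin{equation}\label{d2}
|\phi(z)-c_i|\ge c\,y|\phi'(z)| .
\end{equation}

Let $2\delta\le y\le\tau$ and $l\le4n$. Suppose first that $\dist(x+i\theta,X)\ge\ell/10$ for $-10n\le i\le14n$. Choose good times $j\in[-3n,0]$ and $\tilde j\in[l,l+3n]$. By \eqref{gap}, the bound \eqref{noncrit} applies to them. Together with Lemma \ref{long}(i), it gives $s(z_l)\ge\ell^Ps(z)$. This implies (B2) and (B3).

Otherwise, $x+i\theta$ is within $\ell/10$ of some $a\in X$, for some $i$ in that range. Then $[0,l]\subset[i-30n,i+30n]$. On $[i-30n,i-3n]$ and $[i+3n+1,i+30n]$, the bound \eqref{noncrit} applies. On the remaining interval use \eqref{factor}, where $|g|\ge\ell^P$. With Lemma \ref{long}(i), we obtain
$$
s(z_l)\ge\ell^Ps(z)\prod_{i'}|\phi_a(z_i)-c_{i'}|\qquad\text{and}\qquad y|\phi_a'(z_i)|\ge\ell^Ps(z).
$$
The product has at most $3E$ factors. So \eqref{d1} gives (B2) for the set $\tilde Z$, and \eqref{d2} with \eqref{count} gives (B3). \qed

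\section{Proof of the Jordan Property}

\begin{proof}[Proof of Theorem \ref{stab}]
It suffices to show that every subsequence has a further subsequence along which the conclusion holds. Let $\cK$ be a small compact neighborhood of $\overline{\cD_0}$. The bounds $\beta_k$ on $|\det DH_k|$ near $\cK$ tend to $0$.

The series $\Psi_k$, normalized to have unit derivative at $0$, converge on a disk of definite radius and map it into $\cK$. This is Siegel's majorant estimate for invariant curves \cite{Po}, which depends only on bounds for the map and for the small divisors. Rescale $\Psi_k$ so that $\bbD$ is the largest disk on which it converges and takes values in $\cK$. Then the setting of Section 2 applies, with uniform constants.

Let $\psi$ be the uniformization of $\Delta$ by the upper half-cylinder, with $f\circ\psi=\psi(\cdot+\theta)$. Along a subsequence, $\Psi_k$ converges locally uniformly. By uniqueness of the formal series and maximality of $\Delta$, the limit is
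$$
\Psi_\infty(z)=\big(\psi(z+z_0),\ g\circ\psi(z+z_0-\theta)\big),\qquad\operatorname{Im}z_0\ge0 .
$$

\smallskip
{\it The base of the induction.} Since $\Delta$ is a quasidisk, at bounded heights we have
$$
y|\psi'(z)|\le Cy^\alpha\qquad\text{and}\qquad|\psi(z)-\psi(z')|\ge c|z-z'|\,\sm,
$$
for some $\alpha>0$; see \cite[Chapter 5]{Pom}. So, for a suitable $C_0\ge2$, the map $\Psi_\infty$ satisfies the inequalities of $\bfA$ at all heights in $(0,3]$, with $C_0/4$ in place of $C_0$.

Let $c_i$ be the finitely many zeros of $f'$ on $\partial\Delta$, with multiplicity. Then $|f'(w)|\ge c\prod|w-c_i|$ on $\Delta$. Let $Z$ consist of the real parts of the points $\psi^{-1}(c_i)-z_0$. For $y\le1$, the distance from $\psi(z+z_0)$ to $c_i$ is at least $c\dist(x,Z)^2$. By Koebe's theorem it is also at least $c\,y|\psi'(z+z_0)|$. Finally, $\|\Psi_\infty'(z)\|$ is comparable to $|\psi'(z+z_0-\theta)|$. By the chain rule, $\Psi_\infty$ therefore satisfies (B1)--(B3) with $n=1$ and $2\tau$ in place of the factor $\tau$, for all large $T$.

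Now fix a large $T_1$, and put $\delta_1=e^{-T_1}$. For large $k$, the map $\Psi=\Psi_k$ satisfies the inequalities of $\bfA$ at heights in $[\delta_1,3]$, with constant $C_0/2$. Since $\beta_k\to0$, it also satisfies $\bfB(\delta)$ for $(\log T_1)^{20}\le T\le T_1$.

\smallskip
{\it The induction.} We claim that, if \eqref{Q} holds for all values of the parameter in $[\delta,\delta_1]$, then $\bfA(2\delta)$ holds. The upper bound is immediate. For the lower bound, take a pair of points with heights in $[2\delta,2]$. We may assume that $\sm>e^{-\sqrt T}$. Put
$$
T^*=\max\big(T_1,\ (\log^+(1/2\sm))^2\big)\le T,\qquad\delta^*=e^{-T^*}.
$$
The lower bound is known, with constant $2/C_0$, for pairs with heights at least $2\delta^*$ and scale at most $2\sm$. This follows from \eqref{Q} if $T^*>T_1$, and from the base otherwise.

If one of our two heights is below $2\delta^*$, then $|z-z'|\ge\sm/2$, because $\sm\ge\frac12e^{-\sqrt{T^*}}$. In that case raise both points by $2\delta^*$. This moves their images by at most $C_0\int_{T^*-2}^\infty\omega$, which is much smaller than $\sm^3$. The claim follows.

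We now proceed by induction over the ranges $\delta\in[2^{-i-1}\delta_1,2^{-i}\delta_1]$. The statement $\bfA(4\delta)$ is available from the base or the claim. The statement $\bfB(\delta')$ is available because $(\log T_1)^{20}\le T'\le T/2$. So Proposition \ref{step} applies, and $\bfA(\delta)$ holds for all $\delta>0$.

\smallskip
{\it Conclusion.} Integrating the upper bound in $\bfA$, we see that $\Psi$ extends continuously to the boundary. The two inequalities of $\bfA$ give \eqref{modulus}.

Suppose that $\Psi(z)=\Psi(z')$ for two points of the closed disk. By invariance and continuity, $\Psi(z+u)=\Psi(z'+u)$ for all real $u$. Comparing first Fourier coefficients gives $z=z'$. So $\Psi$ is a homeomorphism of $\overline\bbD$ onto its image.

The modulus of continuity is uniform in $k$, so $\Psi_k\to\Psi_\infty$ uniformly on $\overline\bbD$. Hence $\Psi_k(\overline\bbD)$ lies in the interior of $\cK$ for large $k$. By our normalization, $\bbD$ is then the full disk of convergence, and $\Psi_k(\bbD)$ is the whole Siegel disk.
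\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that the statement fails for a sequence $H_k=(p_k(x)-b_ky,x)$ of degree $d$, with $b_k\to0$ and rotation numbers $\theta_k$ of type $N$. Conjugation by a map $(x,y)\mapsto(\alpha x+\alpha',\alpha y+\alpha')$ preserves the form of $H_k$ and its Jacobian. So we may assume that the fixed point is the origin, and that the largest coefficient of $p_k$ of order at least two has modulus $1$. Then
$$
p_k(0)=0\qquad\text{and}\qquad p_k'(0)=e^{2\pi i\theta_k}+b_ke^{-2\pi i\theta_k}.
$$
Along a subsequence, $\theta_k$ converges to a number $\theta$ of type $N$, and $p_k$ converges to a polynomial $p$ of degree at least two with $p(0)=0$ and $p'(0)=e^{2\pi i\theta}$. By Theorem \ref{1d}, the Siegel disk of $p$ is a quasidisk. Theorem \ref{stab}, with $f=p$ and $g(x)=x$, now gives a contradiction.
\end{proof}

\end{document}
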